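\documentclass[reqno,12pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{coro}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{defi}{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\OK}{\mathcal{O}_{\K}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bbeta}{\boldsymbol{\beta}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\Frac}{\operatorname{Frac}}

\begin{document}

\title{Arithmetic of arbitrary solutions\\ of $E$-operators and $G$-operators}
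\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An arbitrary solution of an $E$-operator or of a $G$-operator involves connexion or Stokes constants whose arithmetic nature is unknown. We prove a linear independence theorem which needs no information on these constants. Let $\omega_1,\ldots,\omega_m$ be any complex numbers. We show that at all but finitely many algebraic points of bounded degree close to $0$, the values of $G$-functions satisfy no unexpected linear relation whose coefficients are combinations of the $\omega_k$ with values of $E$-functions of bounded order, over fields of bounded degree. The $E$-functions may vary with the point. As an application, any transcendental solution of a $G$-operator, holomorphic at an algebraic point $t_0$, is irrational at $t_0+1/b$ for all large integers $b$. Similarly, the Gompertz integral $\int_0^\infty e^{-t}(t+\alpha)^{-1}dt$ and the Bessel values $K_0(\alpha)$ and $Y_0(\alpha)$ are irrational for $\alpha=1+1/b$ and for $\alpha=2^b+1$, with finitely many exceptions. The proof combines Siegel's method in several variables with a version of Roth's lemma for holonomic functions.
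\end{abstract}

\section{Introduction}

In \cite{FR16}, Fischler and Rivoal determined the constants which appear when a solution of an $E$-operator is continued from one point to another. They are built from values of $E$-functions, logarithms, values of $G$-functions and derivatives of the Gamma function. Each of the two classes of functions introduced by Siegel \cite{Siegel} has its own Diophantine theory. These theories say very little about numbers in which both classes occur, or about solutions whose initial conditions are transcendental. In this paper we prove irrationality and linear independence results for such numbers.

We first recall the definitions. Throughout, $\Qbar$ is viewed as a subfield of $\C$.

\begin{defi}
Let $(a_n)_{n\ge0}$ be algebraic numbers. Assume that the moduli of the conjugates of $a_n$, and the least common denominator of $a_0,\ldots,a_n$, are at most $C^{n+1}$ for some $C>0$. The series $\sum a_nz^n/n!$ is an $E$-function, and the series $\sum a_nt^n$ is a $G$-function, provided it satisfies a non-zero homogeneous linear differential equation with polynomial coefficients.
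\end{defi}

Let $\E$ be the ring of values of $E$-functions at algebraic points, and $\GG$ the ring of such values of analytic continuations of $G$-functions. It is conjectured in \cite{FR16} that $\Frac\E\cap\Frac\GG=\Qbar$. Conjectures of the same kind for sums of divergent series are studied in \cite{FRrel}. They would imply that Euler's constant $\gamma$ and Gompertz's constant $\int_0^\infty e^{-t}(t+1)^{-1}dt$ are transcendental.

For a general transcendental $G$-function $g$, it is not even known that $g(1/b)$ is transcendental when the integer $b$ is large. The theorems of Galochkin \cite{Galochkin}, Bombieri \cite{Bombieri} and Chudnovsky \cite{CC} show that its degree tends to infinity with $b$. We filter $\E$ in a way which extends the filtration of $\Qbar$ by the degree.

\begin{defi}
For $s,d\ge1$, let $\E(s,d)$ be the set of all $f(1)$, where $f$ is an $E$-function with coefficients in a number field of degree at most $d$, which satisfies a non-zero homogeneous linear differential equation of order at most $s$ over $\C(z)$.
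\end{defi}

The ring $\E$ is the union of these sets. No bound is put on heights. For instance $\E(2,d)$ contains $\alpha'J_0(\alpha)$ for all $\alpha,\alpha'$ in any number field of degree at most $d$.

We denote by $h$ the absolute logarithmic height. For $d\ge1$ and $0<\delta\le1$ we put
$$
\BB(d,\delta)=\big\{\beta\in\Qbar\;:\;[\Q(\beta):\Q]\le d,\ \ 0<|\beta|\le e^{-\delta h(\beta)}\big\}.
$$
Thus $\BB(1,\delta)$ contains the non-zero fractions $a/b$ with $|a|\le b^{1-\delta}$. Finally, $\A$ denotes the field of Laurent series in $\C((t))$ which are algebraic over $\C(t)$. Our main result is the following.

\begin{theo}\label{th:main}
Let $g_1,\ldots,g_r$ be $G$-functions, linearly independent over $\A$. Let $m,s,d\ge1$ and $0<\delta\le1$. There exists $C>1$ with the following property. Let $\omega_1,\ldots,\omega_m$ be arbitrary complex numbers, and
\begin{equation}\label{eq:V}
V=\omega_1\E(s,d)+\cdots+\omega_m\E(s,d).
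\end{equation}
Say that $\beta\in\BB(d,\delta)$, with $h(\beta)\ge C$, is exceptional if
$$
\xi_1g_1(\beta)+\cdots+\xi_rg_r(\beta)=0
$$
for some $\xi_1,\ldots,\xi_r\in V$, not all zero. Then the heights of the exceptional points lie in a union of at most $m-1$ intervals of the form $[h_0,Ch_0]$. In particular there are only finitely many exceptional points.
\end{theo}

The constant $C$ does not depend on the $\omega_k$. The number $m-1$ is optimal: with the functions $1$ and $g$, any given points $\beta_1,\ldots,\beta_{m-1}$ of large height become exceptional if we take $\omega_k=g(\beta_k)$ and $\omega_m=1$. The example of $1$ and $\sqrt{1+t}$ at $\beta=(1+1/b)^2-1$ shows that $\A$ cannot be replaced with $\C(t)$.

For $m=1$ there is no exceptional point. Taking powers of a single function, we obtain a statement in the direction of the conjecture of \cite{FR16}.

\begin{coro}\label{cor:EG}
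Let $g$ be a transcendental $G$-function and $k\ge1$. If $\beta\in\BB(d,\delta)$ has sufficiently large height, in terms of $g,k,s,d,\delta$ only, then $g(\beta)$ is not a root of a non-zero polynomial of degree at most $k$ with coefficients in $\E(s,d)$.
\end{coro}

The real strength of Theorem \ref{th:main} lies in the case $m\ge2$, because the $\omega_k$ can be taken to be connexion or Stokes constants. We refer to \cite{An00} for $G$-operators and $E$-operators. In the next two theorems $V$ is any set of the form \eqref{eq:V}. The reader may think of $V=\E(1,d)$, which contains all algebraic numbers of degree at most $d$.

\begin{theo}\label{th:G}
Let $y$ be any complex solution of a $G$-operator, holomorphic at $t_0\in\Qbar$ and transcendental over $\C(t)$. Then $y(t_0+\beta)\notin V$ for all but finitely many $\beta\in\BB(d,\delta)$.
\end{theo}

Nothing is assumed about the Taylor coefficients of $y$. The statement is reminiscent of Siegel's theorem that rational points on a curve of positive genus cannot approach an algebraic point within a fixed negative power of their height. Here the curve is the graph of $y$.

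By Andr\'e's theorem \cite{An00}, every solution of an $E$-operator has the form
\begin{equation}\label{eq:F}
F(z)=\sum_{k=0}^{k_0}F_k(z)\log(z)^k,
\end{equation}
where each $F_k$ is a finite $\C$-linear combination of functions $z^aE(z)$, with $a\in\Q$ and $E$ an $E$-function. This includes the sums of the divergent solutions at infinity. The logarithm is what prevents one from applying the Siegel--Shidlovskii theorem to $F$, since each new prime dividing the argument brings in a new transcendental number.

\begin{theo}\label{th:E}
Let $F$ be of the form \eqref{eq:F}, and let $\mathcal U$ be a finitely generated subgroup of $\Qbar^*$. For all but finitely many $\beta\in\BB(d,\delta)$ the following holds. If $\alpha\in(1+\beta)\,\mathcal U$ and $F(\alpha)\in V$, for some determination of $\log\alpha$, then $F_k(\alpha)=0$ for all $k\ge1$.
\end{theo}

\begin{coro}\label{cor:gompertz}
Let $\alpha_b$ denote either $1+1/b$, or $2^b+1$, or the $b$-th Fibonacci number. Let $d\ge1$. For all but finitely many integers $b\ge1$, none of
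$$
\int_0^\infty\frac{e^{-t}}{t+\alpha_b}\,dt,\qquad K_0(\alpha_b),\qquad Y_0(\alpha_b)
$$
is algebraic of degree at most $d$. In particular these numbers are irrational.
\end{coro}

The earlier results on these numbers which we know of are disjunctions, such as those of Mahler \cite{Mahler} and Rivoal \cite{Rivoal}. For instance, for $\alpha>0$ algebraic, either the first integral at $\alpha$ or $\gamma+\log\alpha$ is transcendental. On the side of $G$-functions, the closest work seems to be that of Nagata \cite{Nagata}, on the rational points at which a whole vector of $G$-functions takes rational values.

Proofs of Schanuel's conjecture and of general independence theorems for classical periods have very recently been announced \cite{OA1,OA2}. We know them only through the accounts in \cite{Feng,Xiang}, and we do not use them. Where they apply they give more than our results, with no bound on the degree. According to these accounts they concern the exponential function and periods of algebraic varieties, rather than general $E$-functions. The irrationality of $\gamma$ is still listed as open in \cite{gamma}.

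We do not prove the conjecture of \cite{FR16}. The bounds $s$ and $d$, and the smallness of $\beta$, are essential in our method, and we learn nothing about Euler's or Gompertz's constant themselves. As in Roth's theorem, the proof does not bound the heights of the exceptional points when $m\ge2$.

\medskip

To prove Theorem \ref{th:main} we eliminate the $\omega_k$ between the relations at several exceptional points. This reduces it to the following result, which is of independent interest.

\begin{theo}\label{th:several}
Let $g_1,\ldots,g_r$ be $G$-functions, linearly independent over $\A$. Let $m,s,d\ge1$ and $0<\delta\le1$. There exists $C>1$ such that, if $\beta_1,\ldots,\beta_m\in\BB(d,\delta)$ satisfy
\begin{equation}\label{eq:chain}
h(\beta_1)\ge C,\qquad h(\beta_{l+1})\ge C\,h(\beta_l)\quad(1\le l<m),
\end{equation}
then the $r^m$ products $g_{j_1}(\beta_1)\cdots g_{j_m}(\beta_m)$ satisfy no non-trivial linear relation with coefficients in $\E(s,d)$.
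\end{theo}

We use an auxiliary function with one variable for each point $\beta_l$, and one more variable for the $E$-functions. To reach a precision $e^{-W}$ one needs about $W/h(\beta_l)$ terms of a $G$-function at $\beta_l$, but only about $W/\log W$ terms of an $E$-function. Hence the degrees in the different variables are widely separated, which is the situation of the Thue--Siegel--Roth method. The non-vanishing statement, Proposition \ref{prop:zero}, replaces Shidlovskii's lemma and is arithmetic in nature. Its proof combines Roth's lemma with the argument on minors familiar from \cite{Shid,BB}. Our auxiliary polynomial also depends on extra variables, transported along the dual differential system. This device is close to Chudnovsky's graded Pad\'e approximations \cite{Chud}; see also \cite{FRrat}.

\medskip

The paper is organized as follows. In \S\ref{sec:first} we collect the facts we need on systems of $E$-functions and $G$-functions. The non-vanishing statement is proved in \S\ref{sec:zero}, and Theorem \ref{th:several} in \S\ref{sec:several}. In \S\ref{sec:appl} we deduce the other results.

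\section{First results on $E$-systems and $G$-systems}\label{sec:first}

\subsection{Classical tools}\label{ssec:tools}

The house of an algebraic number is the largest modulus of its conjugates. Let $\K$ be a number field of degree at most $d$, with ring of integers $\OK$. We have $|a|\ge e^{-dh(a)}$ for $a\in\K^*$. If $a\in\OK\setminus\{0\}$ has house at most $H$, then $|a|\ge H^{1-d}$.

We use Siegel's lemma in the following form \cite[\S2.9]{BG}. A system of $M$ homogeneous linear equations in $N>M$ unknowns, with coefficients in $\OK$ of house at most $H\ge1$, has a non-zero solution in $\OK$ of house at most $c(cNH)^{M/(N-M)}$, where $c$ depends only on $\K$.

We also need Roth's lemma \cite[Lemma 6.3.7]{BG}.

\begin{lem}\label{lem:roth}
Let $R\in\Qbar[t_1,\ldots,t_m]$ be non-zero, of degree at most $d_l$ in $t_l$, with $d_l\ge1$. Let $\bbeta\in\Qbar^m$ and $0<\sigma\le1/2$. Assume that $d_{l+1}\le\sigma d_l$ for $l<m$, and that $d_lh(\beta_l)\ge\sigma^{-1}(h(R)+4md_1)$ for all $l$. Then $\partial^{\bj}R(\bbeta)\ne0$ for some $\bj$ with $\sum_l j_l/d_l\le2m\sigma^{1/2^{m-1}}$.
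\end{lem}

Finally, let $\chi_1,\ldots,\chi_\rho$ be linearly independent power series in $m$ variables over $\C$. Then there are multi-indices $\bj_1,\ldots,\bj_\rho$, with $|\bj_i|<\rho$, such that the generalized Wronskian $\det(\partial^{\bj_i}\chi_{i'})$ is not zero \cite{BD}.

\subsection{Systems of $E$-functions}

Let $\xi_1,\ldots,\xi_k\in\E(s,d)$. Any polynomial in these numbers, of degree at most $e$ and with integer coefficients, belongs to $\E(s',d^k)$ for some $s'$ depending only on $s,k,e$. Indeed, the derivatives of the corresponding polynomial in $E$-functions span a space of bounded dimension over $\C(z)$.

\begin{lem}\label{lem:desing}
Let $\xi_1,\ldots,\xi_k\in\E(s,d)$. There exist a number field $\K$ of degree at most $d^k$, and a column $f$ of $ks$ $E$-functions with coefficients in $\K$, such that $f'=Af$ with $A\in M_{ks}(\K[z,1/z])$ and each $\xi_j$ is a $\K$-linear combination of the entries of $f(1)$.
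\end{lem}

\begin{proof}
We use Beukers' desingularization theorem \cite[Theorem 1.5]{Beukers}, in the version over a number field given in \cite[Proposition 2]{FRliou}. It states that a column of $E$-functions over $\K$, linearly independent over $\C(z)$ and solving a first order system over $\K(z)$, can be written as $M\tilde f$. Here $M$ is a square matrix over $\K[z]$, and $\tilde f$ is a column of $E$-functions over $\K$ solving a system over $\K[z,1/z]$.

For each non-zero $\xi_j=\varphi(1)$, apply this to $(\varphi,\varphi',\ldots,\varphi^{(s_j-1)})$, where $s_j\le s$ is the minimal order of an equation for $\varphi$. Then put the columns $\tilde f$ one below the other, and add zero entries if necessary.
\end{proof}

\subsection{Systems of $G$-functions}\label{ssec:G}

From now on $g_1,\ldots,g_r$ are fixed $G$-functions, linearly independent over $\A$, with coefficients in a number field $\K_0$. By adding some of their derivatives we obtain a column $g=(g_1,\ldots,g_n)$ of $G$-functions, linearly independent over $\Qbar(t)$, such that $g'=Bg$ with $B\in M_n(\K_0(t))$. Choose $T\ne0$ such that $T$ and $TB$ have coefficients in $\mathcal O_{\K_0}[t]$, and let $\kappa$ be an upper bound for their degrees.

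If $Z$ is a fundamental matrix, then $(Z^{-1})^{(j)}=j!\,Z^{-1}B_j$, where $B_0=I$ and $(j+1)B_{j+1}=B_j'-BB_j$. By Chudnovsky's theorem \cite{CC} the system satisfies Galochkin's condition, and so does its dual \cite[Chapters IV and VI]{An89}. This means that there are positive integers $\Delta_J\le C_0^{J+1}$ such that $\Delta_JT^jB_j$ has entries in $\mathcal O_{\K_0}[t]$ for $j\le J$. By the recurrence, these entries have degree at most $\kappa j$. After increasing $C_0$, their coefficients have house at most $C_0^{J+1}$.

For a point $\beta$ with $T(\beta)\ne0$, we denote by $Z_\beta$ the fundamental matrix such that $Z_\beta(\beta)=I$.

\begin{lem}\label{lem:galois}
There exists $\varrho>0$ such that $g$ is holomorphic and $T$ does not vanish on $0<|t|<2\varrho$, and such that the following holds. For $0<|\beta|<\varrho$ there is a connected algebraic group $\mathcal H_\beta\subset GL_n(\C)$ with these properties.
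\begin{enumerate}
\item[$(i)$] Every polynomial relation over $\C[t]$ between the entries of $Z_\beta^{-1}$ is also satisfied by those of $\eta Z_\beta^{-1}$, for all $\eta\in\mathcal H_\beta$.
\item[$(ii)$] The vectors formed by the first $r$ entries of $\eta g(\beta)$, for $\eta\in\mathcal H_\beta$, span $\C^r$.
\end{enumerate}
\end{lem}

\begin{proof}
Extract from $g$ an $\A$-basis $\tilde g$ of $\sum_j\A g_j$ which contains $g_1,\ldots,g_r$. Then $\tilde g'=\tilde B\tilde g$, where $\tilde B$ has entries in $\A$. These entries are convergent Laurent series. We take $\varrho$ small enough for them to be holomorphic on $0<|t|<2\varrho$ as well.

Let $k$ be the field generated over $\C(t)$ by the entries of $\tilde B$. The algebraic closure of $k$ in $k(g)$ is contained in $\A$, and $k(g)$ is a regular extension of it. Hence the entries of $\tilde g$ are linearly independent over every algebraic extension of $k$ inside any field containing $k(g)$.

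The field $L=k(Z_\beta)$ of meromorphic germs at $\beta$ is a Picard--Vessiot extension of $k$, and it contains the entries of $g=Z_\beta\,g(\beta)$. Let $\mathcal H_\beta$ be the identity component of its Galois group, embedded in $GL_n(\C)$ by $\sigma(Z_\beta)=Z_\beta\eta_\sigma$; see \cite[Chapter 1]{PS}. Then $(i)$ is clear.

The fixed field of $\mathcal H_\beta$ is algebraic over $k$. By Artin's lemma there exist $\sigma_1,\sigma_2,\ldots$ in $\mathcal H_\beta$ such that $w=\det(\sigma_i(\tilde g_j))$ is not zero. Since $w'=(\operatorname{tr}\tilde B)\,w$ and $\tilde B$ is holomorphic at $\beta$, we have $w(\beta)\neq0$. The value of $\sigma(g)$ at $\beta$ is $\eta_\sigma g(\beta)$, so $(ii)$ follows.
\end{proof}

Now let $D\ge1$ and $\bbeta=(\beta_1,\ldots,\beta_m)$, with $0<|\beta_l|<\varrho$. We put $\bt=(t_1,\ldots,t_m)$. Let $v(\bt)$ be the column of all monomials in the entries of the matrices $Z_{\beta_l}^{-1}(t_l)$, of degree at most $D$ in each of these matrices. Its length $q$ depends only on $n,m,D$, and $v(\bbeta)\in\{0,1\}^q$.

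The column $v$ solves an integrable system, which is a tensor product of $m$ systems in one variable. This system has a fundamental matrix which is holomorphic and invertible at $\bbeta$. Every solution $y$ satisfies
$$
\frac1{\bj!}\partial^{\bj}y=\mathcal M_{\bj}(\bt)\,y,
$$
where the matrices $\mathcal M_{\bj}$ are obtained from the $B_j$ by Leibniz' formula. Put $\Theta_{\bJ}=\prod_l\Delta_{J_l}^DT(t_l)^{J_l}$. We obtain, for $\bj\le\bJ$:
\begin{equation}\label{eq:galochkin}
\begin{array}{c}
\Theta_{\bJ}\mathcal M_{\bj}\text{ has entries in }\mathcal O_{\K_0}[\bt],\text{ of degree at most }\kappa J_l\text{ in }t_l,\\[2pt]
\text{with coefficients of house at most }C_D^{|\bJ|+1}.
\end{array}
\end{equation}
The constant $C_D$ depends only on $g,m,D$. It is important that $\kappa$ does not depend on $D$.

\section{A Roth lemma for holonomic functions}\label{sec:zero}

\subsection{Notation and statement of Proposition \ref{prop:zero}}

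Let $\K\supset\K_0$ be a number field of degree at most $d$, and let $\bbeta\in\K^m$ and $v$ be as in \S\ref{ssec:G}. Let $u=(u_1,\ldots,u_p)$ be a column of functions holomorphic at $z=1$, such that
$$
u'=\mathcal Au,\qquad\mathcal A\in M_p(\K[z,1/z]),\qquad u(1)\in\K^p.
$$
By induction on $i$, there is a positive integer $c$ such that
\begin{equation}\label{eq:ui}
c^{i+1}u^{(i)}(1)\text{ has entries in }\OK,\text{ and }u^{(i)}(1)\text{ has entries of house at most }c^{i+1}i!.
\end{equation}

Given a large real number $W$, we put
\begin{equation}\label{eq:N}
N_0=\lfloor W/\log W\rfloor,\qquad N_l=\lfloor W/h(\beta_l)\rfloor\quad(1\le l\le m).
\end{equation}
The symbols $O$ and $o$ refer to $W\to\infty$, and may depend on all the other data. Thus
$$
N_0=o(W),\qquad N_0\log N_0\sim\log N_0!\sim W,
$$
and any quantity $o(W)$ is eventually smaller than $N_m$.

We call a polynomial $\sum p_{i,\bj}\,z^i\bt^{\bj}/i!$ \emph{integral} if all the $p_{i,\bj}$ lie in $\OK$. Its \emph{size} is the least $S\ge0$ such that their houses are at most $e^S$. Integral polynomials form a ring, which contains $\OK[z,\bt]$ and is stable under differentiation.

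The \emph{index} $\ind\psi$ of a germ $\psi$ at $\bbeta$ is the least value of $\sum_lj_l/N_l$ such that $\partial^{\bj}\psi(\bbeta)\ne0$. We say that $(i,\bj)$ is \emph{small} if $i<N_0$ and $\sum_lj_l/N_l<1$.

\begin{prop}\label{prop:zero}
Let $C_1>0$. There exists $C_2$, depending only on $C_1,m,d,p,q$, with the following property. Assume that $h(\beta_1)\ge C_2$, that $h(\beta_{l+1})\ge C_2h(\beta_l)$ for $l<m$, and that $W$ is large enough. Let $P_{ab}$ be integral polynomials of size at most $C_1N_1$, of degree less than $N_0$ in $z$ and less than $N_l$ in $t_l$. If
$$
\phi=\sum_{a=1}^p\sum_{b=1}^qP_{ab}(z,\bt)\,u_a(z)\,v_b(\bt)
$$
is not identically zero, then $\partial_z^i\partial^{\bj}\phi(1,\bbeta)\ne0$ for some small $(i,\bj)$.
\end{prop}

How large $W$ must be depends on $\K,u,v,\bbeta,C_1$, but not on the $P_{ab}$.

\subsection{Proof of Proposition \ref{prop:zero}}

We put
$$
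\eps=\frac1{9dp},\qquad\sigma=\Big(\frac{\eps}{8mq}\Big)^{2^{m-1}},\qquad C_2=\frac{C_1+9m+2}{\sigma}.
$$
In particular $(C_1+1)N_1\le\eps W$. We assume that all small derivatives of $\phi$ vanish at $(1,\bbeta)$, and we derive a contradiction.

\medskip

\noindent\emph{Step 1: separation of the variables.} Choose a basis $(u_a)_{a\in I}$ of $\sum_a\K(z)u_a$ and a basis $(v_b)_{b\in J}$ of $\sum_b\K(\bt)v_b$. After multiplying $\phi$ by a fixed non-zero polynomial, which preserves our assumption, we may suppose that $P_{ab}=0$ unless $a\in I$ and $b\in J$. The degrees have increased by $O(1)$, and the sizes are now at most $(C_1+1)N_1$.

The functions $z^iu_a/i!$, with $a\in I$, are linearly independent over $\K$, and so are the functions $\bt^{\bj}v_b$, with $b\in J$. Let $M$ be the matrix of the coefficients of $\phi$ with respect to these two families, with rows indexed by $(a,i)$. Its rank $k$ satisfies $1\le k=O(N_0)$.

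The columns of $M$ define functions of $z$, which span a $\K$-vector space $\mathcal E$. The rows define functions of $\bt$, which span a $\K$-vector space $\mathcal G$. Both spaces have dimension $k$, and $\phi\in\mathcal E\otimes\mathcal G$ defines an isomorphism $\mathcal E^*\to\mathcal G$.

Let $\mathcal E_0\subset\mathcal E$ be the subspace of functions of order at least $N_0$ at $1$. Let $\mathcal G_0\subset\mathcal G$ be the subspace of functions of index at least $1$. The annihilator of $\mathcal E_0$ is spanned by the derivatives of order $i<N_0$ at $1$. By our assumption the isomorphism maps it into $\mathcal G_0$. Therefore
\begin{equation}\label{eq:rank}
k-\dim\mathcal E_0\le\dim\mathcal G_0.
\end{equation}

\medskip

\noindent\emph{Step 2: $\dim\mathcal G_0\le\eps k$.} Choose $k$ independent rows of $M$. They define functions $\Psi_1v,\ldots,\Psi_kv$, where the $\Psi_i$ are row vectors over $\OK[\bt]$. Let $\Psi=(\Psi_1,\ldots,\Psi_k)$, a row of length $kq$.

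Consider the direct sum of $k$ copies of the system satisfied by $v$, and a fundamental matrix $\mathbf Y$ of it at $\bbeta$. The functions $\Psi y$, where $y$ runs through its solutions, form a $\C$-vector space $\mathcal Y$ of dimension $\rho\le kq$ which contains $\mathcal G$. Note that $\rho=o(W)$.

The elements of $\mathcal G$ have Taylor coefficients in $\K$ at $\bbeta$, so a $\K$-basis of $\mathcal G_0$ can be completed to a basis $\chi_1,\ldots,\chi_\rho$ of $\mathcal Y$. Choose $\bj_1,\ldots,\bj_\rho$, with $|\bj_i|<\rho$, such that the matrix $\mathbf W=(\partial^{\bj_i}\chi_{i'}/\bj_i!)$ has non-zero determinant. Its entries are holomorphic at $\bbeta$, and those of $\dim\mathcal G_0$ of its columns have index at least $1-\rho/N_m\ge1/2$. Hence
$$
\ind(\det\mathbf W)\ge\tfrac12\dim\mathcal G_0.
$$

For every solution $y$ we have $\partial^{\bj}(\Psi y)/\bj!=\Psi_{[\bj]}\,y$, where
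$$
\Psi_{[\bj]}=\sum_{\bj'\le\bj}\frac{\partial^{\bj-\bj'}\Psi}{(\bj-\bj')!}\,\mathcal M_{\bj'}^{\oplus k}.
$$
Let $\mathbf N$ be the matrix with rows $\Psi_{[\bj_1]},\ldots,\Psi_{[\bj_\rho]}$. The entries of $\Psi\mathbf Y$ span $\mathcal Y$, so $\mathbf{NY}=\mathbf{WC}$ for a constant matrix $\mathbf C$ of rank $\rho$. It follows from $\mathbf N=\mathbf{WCY}^{-1}$ that $\mathbf N$ has a non-zero minor of order $\rho$, and that this minor is the product of $\det\mathbf W$ with a holomorphic function.

Multiply each row of $\mathbf N$ by $\Theta_{\bJ}$, with $\bJ=(\rho,\ldots,\rho)$. By \eqref{eq:galochkin} the entries become polynomials in $\OK[\bt]$ of degree at most $N_l+O(\rho)\le2N_l$ in $t_l$. A divided derivative multiplies the coefficients of $\Psi$ by integers at most $2^{mN_1+O(1)}$. Hence the logarithms of the houses of the coefficients of these entries are at most $(C_1+m+1)N_1$. Our minor becomes a non-zero polynomial $R\in\OK[\bt]$ such that
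$$
\deg_{t_l}R\le2\rho N_l,\qquad h(R)\le\rho(C_1+m+2)N_1,\qquad\ind R\ge\tfrac12\dim\mathcal G_0.
$$

We apply Lemma \ref{lem:roth} with $d_l=2\rho N_l$. We have $d_{l+1}/d_l\le2/C_2\le\sigma$, and
$$
\sigma^{-1}\big(h(R)+4md_1\big)\le\sigma^{-1}\rho(C_1+9m+2)N_1\le\rho W\le d_lh(\beta_l).
$$
Therefore $\ind R\le4m\rho\,\sigma^{1/2^{m-1}}$, and $\dim\mathcal G_0\le8mkq\,\sigma^{1/2^{m-1}}=\eps k$.

\medskip

\noindent\emph{Step 3: an element of $\mathcal E_0$ of small size.} By \eqref{eq:rank} and Step 2, the codimension $k_1$ of $\mathcal E_0$ in $\mathcal E$ is at most $\eps k$. Choose $k$ independent columns of $M$. They define functions $\phi_j=S_ju$, where each $S_j$ is a row of integral polynomials in $z$, of degree at most $N_0+O(1)$ and size at most $\eps W$.

The condition $\sum_j\lambda_j\phi_j\in\mathcal E_0$ is equivalent to $k_1$ of the equations $\sum_j\lambda_j\phi_j^{(i)}(1)=0$, with $i<N_0$. The derivatives of the $S_j$ at $1$ have the common denominator $(N_0+O(1))!$, and house at most $e^{\eps W+1}$. By \eqref{eq:ui}, after clearing denominators the coefficients of our equations have house at most $e^{(2+\eps)W+o(W)}\le e^{3W}$.

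Since $k_1/(k-k_1)\le2\eps$, Siegel's lemma gives a non-zero solution $(\lambda_j)$ in $\OK$ of house at most $e^{6\eps W+o(W)}$; this is trivial if $k_1=0$. We obtain a row $S$ of integral polynomials, of degree at most $N_0+O(1)$ and size at most $8\eps W$, such that $Su$ is not zero and has order at least $N_0$ at $1$.

\medskip

\noindent\emph{Step 4: conclusion.} The functions $Sy$, with $y'=\mathcal Ay$, form a space of dimension $\rho'\le p$ which contains $Su$. Its Wronskian has order at least $N_0-p$ at $1$. Put $S_{[0]}=S$ and $S_{[j+1]}=S_{[j]}'+S_{[j]}\mathcal A$. As in Step 2, the matrix with rows $S_{[0]},\ldots,S_{[\rho'-1]}$ has a non-zero minor of order $\rho'$ which is a holomorphic multiple of this Wronskian.

After multiplication by a fixed monomial, this minor becomes an integral polynomial $R(z)$ of degree at most $pN_0+O(1)$. Its size $\Sigma$ is at most $8p\eps W+o(W)$, because the multinomial coefficients which arise in a product of at most $p$ factors contribute $O(N_0)$ to it.

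Let $r_jz^j/j!$ be the term of lowest degree of $R$. On the circle $|z|=N_0$ we have $|R(z)|\le e^{\Sigma+N_0}$. Jensen's inequality, applied to $R(z)/z^j$ on the disk $|z|\le N_0$, gives
$$
|r_j|\,\frac{N_0^j}{j!}\le N_0^{-(N_0-p)}\,e^{\Sigma+N_0}.
$$
Here $|r_j|\ge e^{-(d-1)\Sigma}$, and $N_0^j/j!\ge e^{-O(N_0)}$ since $j=O(N_0)$. Hence
$$
W\le d\,\Sigma+o(W)\le\tfrac89W+o(W).
$$
This contradiction proves Proposition \ref{prop:zero}.\qed

\section{Linear independence at several points}\label{sec:several}

This section is devoted to the proof of Theorem \ref{th:several}. We assume that \eqref{eq:chain} holds and that
\begin{equation}\label{eq:relation}
\sum_{1\le j_1,\ldots,j_m\le r}\xi_{j_1,\ldots,j_m}\,g_{j_1}(\beta_1)\cdots g_{j_m}(\beta_m)=0,
\end{equation}
with coefficients in $\E(s,d)$ which are not all zero.

\subsection{Notation and choice of parameters}

Let $f$ and $A$ be given by Lemma \ref{lem:desing} for these $r^m$ coefficients. Let $\K$ be the field generated by the field of that lemma, by $\K_0$ and by the $\beta_l$. Its degree is at most $d'=[\K_0:\Q]\,d^{m+r^m}$. We consider the column
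$$
\Phi(z,\bt)=f(z)\otimes g(t_1)\otimes\cdots\otimes g(t_m),
$$
of length $\nu=sr^mn^m$. For a row $X$ of length $\nu$ we put $\Lambda(X)=X\Phi(1,\bbeta)$. After multiplication by a positive integer, \eqref{eq:relation} reads
$$
\Lambda(x)=0
$$
for a row $x\in\OK^\nu$, obtained by expressing the coefficients of \eqref{eq:relation} in terms of $f(1)$. We fix integers $\tau$ and $D$ such that
\begin{equation}\label{eq:tau}
\delta\tau>d'\big(8+m(\kappa+1)\big),\qquad D=2\nu\tau^{m+1}.
\end{equation}

The constants $C_3,C_4,\ldots$ below depend only on $g,m,s,d,\delta$, and $C$ is taken large in terms of them. Since $|\beta_l|\le e^{-\delta C}$, we may assume that $|\beta_l|<\varrho$. We use the notation \eqref{eq:N} and let $W\to\infty$. Then $N_m\le\cdots\le N_1\le W/C$. The $E$-functions will only affect terms $o(W)$, which is why $C$ does not depend on them.

Let $Y(z)$ be the fundamental matrix of $y'=Ay$ with $Y(1)=I$, and put
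$$
\mathcal Z(z,\bt)=Y(z)\otimes Z_{\beta_1}(t_1)\otimes\cdots\otimes Z_{\beta_m}(t_m).
$$
It is holomorphic and invertible on the polydisk $\mathcal D$ defined by $|z-1|\le1/2$ and $|t_l-\beta_l|\le|\beta_l|/2$. We have $\Phi=\mathcal Z\,\Phi(1,\bbeta)$.

Finally, let $\mathcal H$ be the connected group of all $\eta=I\otimes\eta_1\otimes\cdots\otimes\eta_m$, with $\eta_l\in\mathcal H_{\beta_l}$. Up to a non-zero factor, $\Lambda(x\eta)$ is the left hand side of \eqref{eq:relation} with $g(\beta_l)$ replaced by $\eta_lg(\beta_l)$. By Lemma \ref{lem:galois}$(ii)$,
\begin{equation}\label{eq:nonzero}
\text{the function }\eta\mapsto\Lambda(x\eta)\text{ is not identically zero on }\mathcal H.
\end{equation}

\subsection{The auxiliary function}

Let $X$ be a row of $\nu$ variables and $U$ one more variable. We look for a non-zero polynomial $P(z,\bt;X,U)$, homogeneous of degree $D$ in $(X,U)$. Its coefficients are to be integral polynomials of degree less than $N_0$ in $z$ and less than $N_l$ in $t_l$. Write
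$$
F(z,\bt;X)=P\big(z,\bt;X,X\Phi(z,\bt)\big)=\sum_{i,\bj}F_{i,\bj}(X)\,\frac{z^i}{i!}\,\bt^{\bj}.
$$
We require that
\begin{equation}\label{eq:vanish}
F_{i,\bj}=0\quad\text{whenever }i<\tau N_0\text{ and }j_l<\tau N_l\text{ for all }l.
\end{equation}
There are $N_0\cdots N_m\binom{D+\nu}{\nu}$ unknowns and $\tau^{m+1}N_0\cdots N_m\binom{D+\nu-1}{\nu-1}$ equations. By \eqref{eq:tau} the ratio of these numbers is at least $2$.

A monomial of degree at most $D$ in the entries of $\Phi$ is the product of an $E$-function of $z$ with monomials in the $G$-functions $g_j(t_l)$. Multiplication of a series $\sum a_iz^i/i!$ by $z^{i'}/i'!$ only introduces binomial coefficients. Hence, after clearing denominators, the coefficients of our equations have house at most $e^{O(N_0)}C_3^{N_1}$. By Siegel's lemma there is a solution $P\ne0$ whose coefficients have size at most $C_4N_1$. If $\|\cdot\|$ denotes the largest modulus of the coefficients of a polynomial, then for all $(i,\bj)$ we have
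\begin{equation}\label{eq:Fij}
\|F_{i,\bj}\|\le e^{C_4N_1+O(i+1)}\,C_5^{|\bj|}.
\end{equation}

We now transport $P$ to the point $(1,\bbeta)$, by putting
$$
Q(z,\bt;X,U)=P\big(z,\bt;X\mathcal Z^{-1},U\big)=\sum_{i,\bj}Q_{i,\bj}(X,U)\,(z-1)^i(\bt-\bbeta)^{\bj}.
$$
The $Q_{i,\bj}$ belong to the space $\mathcal P$ of complex forms of degree $D$ in $(X,U)$, and they are not all zero. Since $X\mathcal Z^{-1}\Phi=\Lambda(X)$, we have
\begin{equation}\label{eq:QF}
Q\big(z,\bt;X,\Lambda(X)\big)=F\big(z,\bt;X\mathcal Z^{-1}\big).
\end{equation}

\begin{lem}\label{lem:upper}
If $(i,\bj)$ is small, then $\|Q_{i,\bj}(X,\Lambda(X))\|\le e^{-(\delta\tau-d'-1)W}$.
\end{lem}

\begin{proof}
We may assume that $4C_5|\beta_l|\le1$. We bound $F$ on $\mathcal D$ using \eqref{eq:vanish} and \eqref{eq:Fij}. The terms with $i\ge\tau N_0$ contribute at most $e^{C_4N_1-\tau W+o(W)}$. Those with $j_l\ge\tau N_l$ contribute at most
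$$
e^{C_4N_1+O(1)}(2C_5|\beta_l|)^{\tau N_l}\le e^{C_6N_1-\delta\tau W+O(1)}.
$$
The matrix $\mathcal Z^{-1}$ is bounded on $\mathcal D$. So the coefficients of \eqref{eq:QF} are at most $e^{C_7N_1-\delta\tau W}$ there.

Cauchy's inequality introduces the factor $2^i\prod_l(2/|\beta_l|)^{j_l}$. Since $(i,\bj)$ is small and $|\beta_l|^{-N_l}\le e^{d'W}$, this factor is at most $2^{N_0+N_1}e^{d'W}$. The lemma follows because $N_1\le W/C$.
\end{proof}

\subsection{Use of the relation}

The relation $\Lambda(x)=0$ shows that $Q_{i,\bj}(x,0)$ is very small. However these numbers might all vanish. We therefore replace evaluation at $(x,0)$ with a suitable leading coefficient. For a multi-index $\mu$ and $k\ge0$, with $|\mu|+k\le D$, and for $R\in\mathcal P$, let
$$
\ell_{\mu,k}(R)=\text{the coefficient of }X^\mu U^k\text{ in }R(x+X,U).
$$

\begin{lem}\label{lem:functional}
There exists $(\mu,k)$ such that $\ell=\ell_{\mu,k}$ does not vanish on all the $Q_{i,\bj}$, and
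$$
|\ell(Q_{i,\bj})|\le c'\,\big\|Q_{i,\bj}(X,\Lambda(X))\big\|
$$
for all $(i,\bj)$, where $c'$ is independent of $W$.
\end{lem}

\begin{proof}
Let $\mathcal S\subset\mathcal P$ be the span of all the $Q_{i,\bj}$. We first show that $\mathcal S$ is stable under $R(X,U)\mapsto R(X\eta,U)$, for $\eta\in\mathcal H$. A linear form $\lambda$ vanishes on $\mathcal S$ if and only if $\lambda(Q)$ is the zero function of $(z,\bt)$. Fix $l$, and expand this identity in Taylor series with respect to the variables other than $t_l$. Each coefficient is a polynomial relation over $\C[t_l]$ between the entries of $Z_{\beta_l}^{-1}$. By Lemma \ref{lem:galois}$(i)$ we may replace $Z_{\beta_l}^{-1}$ with $\eta_lZ_{\beta_l}^{-1}$. This amounts to replacing $X$ with $X\eta$ in $Q$, where $\eta$ has the single non-trivial factor $\eta_l$. Such elements generate $\mathcal H$, so the stability follows.

Among the $(\mu,k)$ such that $\ell_{\mu,k}$ is non-zero on $\mathcal S$, choose one for which $(|\mu|,k)$ is minimal in lexicographic order. Let $\mathcal P_{\mu,k}$ be the subspace of all $R\in\mathcal P$ with the following property: for every $y\in x\mathcal H$, the polynomial $R(y+X,U)$ has no term of degree less than $|\mu|$ in $X$, and its terms of degree $|\mu|$ in $X$ are divisible by $U^k$. By minimality and stability, $\mathcal S\subset\mathcal P_{\mu,k}$.

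We claim that $\ell(R)=0$ if $R\in\mathcal P_{\mu,k}$ and $R(X,\Lambda(X))=0$. For $y\in x\mathcal H$, the coefficient of $X^\mu$ in $R(y+X,U)$ can be written as $U^kR_1(y,U)$, where $R_1$ is a polynomial. There are no terms of lower degree in $X$. Hence the coefficient of $X^\mu$ in $R(y+X,\Lambda(y)+\Lambda(X))$ is
$$
\Lambda(y)^k\,R_1(y,\Lambda(y)),
$$
and by assumption it is zero. The variety $\mathcal H$ is irreducible, so \eqref{eq:nonzero} implies that $R_1(x\eta,\Lambda(x\eta))=0$ for all $\eta\in\mathcal H$. Taking $\eta=I$ and using $\Lambda(x)=0$, we get $\ell(R)=R_1(x,0)=0$. This proves the claim.

Thus, on the finite dimensional space $\mathcal P_{\mu,k}$, the form $\ell$ factors through the linear map $R\mapsto R(X,\Lambda(X))$. This gives the required inequality. The constant depends on $W$ only through $(\mu,k)$, which takes finitely many values.
\end{proof}

\subsection{End of the proof of Theorem \ref{th:several}}

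Let $u$ be the column of all monomials of degree at most $D$ in the entries of $Y^{-1}$. It is as in \S\ref{sec:zero}, and its length $p$ depends only on $sr^m$ and $D$. Let $v$ be as in \S\ref{ssec:G}. By Lemma \ref{lem:functional} the function $\phi=\ell(Q)$ is not zero. It has the form
$$
\phi=\sum_{a,b}P_{ab}\,u_av_b,
$$
where the $P_{ab}$ are $\OK$-linear combinations, with coefficients of house $O(1)$, of the coefficients of $P$. So they are integral, of size at most $(C_4+1)N_1$.

We apply Proposition \ref{prop:zero} with $C_1=C_4+1$, and with $d'$ in place of $d$. The constant $C_2$ then depends only on $g,m,s,d,\delta$, and we may assume that $C\ge C_2$. We obtain a small $(i,\bj)$ such that
$$
\zeta=\ell(Q_{i,\bj})=\frac1{i!\,\bj!}\,\partial_z^i\partial^{\bj}\phi(1,\bbeta)\ne0.
$$

Let us bound $\zeta$ from below. We expand it by Leibniz' formula. The divided derivatives of $z^{i'}/i'!$ at $1$, for $i'<N_0$, have the common denominator $N_0!$. Those of $u$ are controlled by \eqref{eq:ui}, and those of $v$ are the columns $\mathcal M_{\bj'}(\bbeta)v(\bbeta)$. Put $\bJ=(N_1,\ldots,N_m)$ and
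$$
\Omega=c^{N_0}\,N_0!^2\;\Theta_{\bJ}(\bbeta)\neq0.
$$
By \eqref{eq:galochkin} we have $\Omega\zeta=\Pi(\bbeta)$, where $\Pi\in\OK[\bt]$ has degree at most $(\kappa+1)N_l$ in $t_l$. The sum of the houses of the coefficients of $\Pi$ is at most $e^{2W+C_8N_1}\le e^{3W}$. Since $|\beta_l|\le1$, we also have $|\Omega|\le e^{3W}$. Therefore
$$
h(\Omega\zeta)\le3W+\sum_{l=1}^m(\kappa+1)N_lh(\beta_l)\le\big(3+m(\kappa+1)\big)W,
$$
and
$$
\log|\zeta|\ge-d'\big(6+m(\kappa+1)\big)W.
$$
On the other hand, Lemmas \ref{lem:upper} and \ref{lem:functional} give
$$
\log|\zeta|\le-(\delta\tau-d'-1)W+O(1).
$$
By \eqref{eq:tau} these two inequalities are incompatible when $W$ is large. Theorem \ref{th:several} is proved.\qed

\section{Application to arbitrary solutions}\label{sec:appl}

\subsection{Proof of Theorem \ref{th:main}}

There exist $s_1\ge s$ and $d_1\ge d$ such that every determinant of order at most $m$ with entries in $\E(s,d)$ belongs to $\E(s_1,d_1)$. Let $C$ be a constant for which Theorem \ref{th:several} holds with $s_1,d_1,\delta$ and any number of points up to $m$. We shall prove that there are no exceptional points $\beta_1,\ldots,\beta_m$ satisfying \eqref{eq:chain}.

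Assume the contrary, and let $\omega$ be the column $(\omega_1,\ldots,\omega_m)$. For each $l$ there are rows $w_{l1},\ldots,w_{lr}\in\E(s,d)^m$ such that the numbers $w_{lj}\,\omega$ are not all zero, whereas the row
$$
y_l=\sum_{j=1}^rg_j(\beta_l)\,w_{lj}
$$
satisfies $y_l\,\omega=0$. For $I\subset\{1,\ldots,m\}$, let $L_I\subset\C^m$ be the span of the $w_{lj}$ with $l\in I$ and $1\le j\le r$.

Choose a minimal non-empty set $I$ such that $\dim L_I\le|I|$. It exists, because $\{1,\ldots,m\}$ has this property. Every non-empty proper subset $J$ of $I$ satisfies $\dim L_J\ge|J|+1$, and $L_{\{l\}}\ne0$ for all $l$. Hence $\dim L_I=|I|$, and $\dim L_J\ge|J|$ for all $J\subset I$. By Rado's theorem on independent transversals \cite{Rado}, there are indices $j(l)$ such that the rows $w_{l,j(l)}$, for $l\in I$, are linearly independent.

Choose $|I|$ columns on which these rows have a non-zero minor. By multilinearity, the corresponding minor of the rows $y_l$, for $l\in I$, is a linear combination of the products $\prod_{l\in I}g_{j_l}(\beta_l)$. Its coefficients lie in $\E(s_1,d_1)$, and one of them is not zero. The points $\beta_l$ with $l\in I$ still satisfy \eqref{eq:chain}, so by Theorem \ref{th:several} this minor does not vanish.

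Thus the rows $y_l$, for $l\in I$, form a basis of $L_I$. They all annihilate $\omega$, so $w_{lj}\,\omega=0$ for all $l\in I$ and all $j$. This is a contradiction.

By Northcott's theorem, $\BB(d,\delta)$ has only finitely many elements of bounded height. Let $h_1$ be the least height of an exceptional point, $h_2$ the least such height which is at least $Ch_1$, and so on. We have shown that this process stops after at most $m-1$ steps. The intervals $[h_l,Ch_l]$ then contain the heights of all exceptional points.\qed

\medskip

Corollary \ref{cor:EG} is the case $m=1$, $\omega_1=1$, for the functions $1,g,\ldots,g^k$. In the same way, one may apply Theorem \ref{th:main} to the monomials of bounded degree in several $G$-functions which are algebraically independent over $\C(t)$.

\subsection{Solutions of $G$-operators}

Let us prove Theorem \ref{th:G}. The solutions of a $G$-operator which are holomorphic at $t_0\in\Qbar$ have a basis consisting of $G$-functions of $t-t_0$ \cite[\S3]{An00}. So we can write
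$$
y(t_0+t)=\sum_ic_i\,y_i(t),
$$
with $c_i\in\C$ and finitely many $G$-functions $y_i$. Choose, among $1$ and the $y_i$, an $\A$-basis $g_1=1,g_2,\ldots,g_r$ of the $\A$-vector space they span. Write $y_i=\sum_ja_{ij}g_j$ with $a_{ij}\in\A$.

By uniqueness, the series $a_{ij}$ are fixed by every automorphism of $\C$ over $\Qbar$ acting on coefficients. Hence they have algebraic coefficients, and they are algebraic over $\Qbar(t)$. It follows that for small $\beta\in\BB(d,\delta)$ the numbers $a_{ij}(\beta)$ are algebraic of bounded degree.

Put $b_j=\sum_ic_ia_{ij}$. Since $y$ is transcendental, $b_j\ne0$ for some $j\ge2$. Then $b_j(\beta)\ne0$ as soon as $\beta$ is small enough, and this holds for all but finitely many $\beta\in\BB(d,\delta)$. If $y(t_0+\beta)=\xi\in V$ for such a point, then
$$
\big(b_1(\beta)-\xi\big)\,g_1(\beta)+\sum_{j=2}^rb_j(\beta)\,g_j(\beta)=0
$$
is a non-trivial relation. Its coefficients belong to a fixed set of the form \eqref{eq:V}, whose constants are the $\omega_k$ and the $c_i$. By Theorem \ref{th:main} this happens for only finitely many $\beta$.\qed

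\subsection{Solutions of $E$-operators}

Let us prove Theorem \ref{th:E}. Let $\lambda_0=2i\pi$, and let $\lambda_1,\ldots,\lambda_e$ be logarithms of generators of $\mathcal U$. Let $\beta\in\BB(d,\delta)$ with $|\beta|<1$, and $\alpha\in(1+\beta)\,\mathcal U$. Any determination of $\log\alpha$ has the form
$$
\log\alpha=\lambda+\log(1+\beta),\qquad\lambda\in\Z\lambda_0+\cdots+\Z\lambda_e,
$$
where $\log(1+t)$ denotes the usual power series.

The degree of $\alpha$ is bounded. Hence, for each of the finitely many functions $z^aE(z)$ which occur in \eqref{eq:F}, the number $\alpha^aE(\alpha)$ belongs to a set $\E(s_2,d_2)$ which is independent of $\alpha$. Assume that $F(\alpha)=\xi\in V$, and consider the polynomial
$$
R(X)=\sum_{k=0}^{k_0}F_k(\alpha)(\lambda+X)^k-\xi,
$$
which vanishes at $X=\log(1+\beta)$. Its coefficients belong to a fixed set of the form \eqref{eq:V}. The constants of this set are the $\omega_k$, together with the products of the complex coefficients in \eqref{eq:F} by monomials of degree at most $k_0$ in $\lambda_0,\ldots,\lambda_e$.

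The $G$-functions $\log(1+t)^k$, for $0\le k\le k_0$, are linearly independent over $\A$. By Theorem \ref{th:main}, $R$ is the zero polynomial unless $\beta$ belongs to a fixed finite set. If $R=0$, then $F_k(\alpha)=0$ for all $k\ge1$.\qed

\medskip

We conclude with Corollary \ref{cor:gompertz}. For $z>0$, and with $H_k=1+\frac12+\cdots+\frac1k$, we have
\begin{align*}
\int_0^\infty\frac{e^{-t}}{t+z}\,dt&=-e^z\big(\log z+\gamma\big)-e^z\sum_{k\ge1}\frac{(-z)^k}{k\cdot k!},\\
K_0(z)&=-\Big(\log\frac z2+\gamma\Big)I_0(z)+\sum_{k\ge1}\frac{H_k}{k!^2}\Big(\frac z2\Big)^{2k},\\
\frac\pi2\,Y_0(z)&=\Big(\log\frac z2+\gamma\Big)J_0(z)-\sum_{k\ge1}\frac{(-1)^kH_k}{k!^2}\Big(\frac z2\Big)^{2k}.
\end{align*}
So the three functions have the form \eqref{eq:F}, with $F_1$ equal to $-e^z$, $-I_0(z)$ and $\frac2\pi J_0(z)$ respectively. None of these vanishes at a positive algebraic point; for $J_0$ this is Siegel's theorem \cite{Siegel}.

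Let $\varphi=(1+\sqrt5)/2$, and let $\mathcal U$ be generated by $2$, $\varphi$ and $\sqrt5$. In the three cases of the corollary we have $\alpha_b\in(1+\beta_b)\,\mathcal U$, with
$$
\beta_b=1/b,\qquad\beta_b=2^{-b},\qquad\beta_b=-(-\varphi^{-2})^b
$$
respectively. In each case the $\beta_b$ are pairwise distinct elements of $\BB(2,1)$. The corollary follows from Theorem \ref{th:E}, with $V=\E(1,\max(d,2))$.

\def\refname{Bibliography}
\end{document}
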